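\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\step}[1]{\par\medskip\noindent\underline{#1}\ }
\newenvironment{pf}{\par\noindent\textbf{Proof:}}{\hfill$\Box$\par\bigskip}

\begin{document}

\begin{center}
{\large \textbf{The isomorphism problem for locally reducible Artin groups.}}
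\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We solve the isomorphism problem for the Artin groups with no parabolic subgroup of type $A_3$, $B_3$ or $H_3$. Such a group is isomorphic to another Artin group exactly when the two defining graphs are related by diagram twists and by a new move that we call a slide. Twists suffice for $2$-dimensional Artin groups, and even Artin groups are rigid.

In general twists do not suffice: we exhibit two isomorphic Artin groups whose Coxeter groups are not isomorphic. This answers two questions of Charney in the negative.
\end{abstract}

\tableofcontents

\section{Introduction.}

Consider a finite simplicial graph $\Gamma$ with vertex set $S$, in which each edge $\{a,b\}$ carries a label $m_{ab}\geq 2$. The associated \textbf{Artin group} is
$$A_\Gamma=\langle\, S \mid \underbrace{aba\cdots}_{m_{ab}}=\underbrace{bab\cdots}_{m_{ab}} \text{ for each edge } \{a,b\}\,\rangle,$$
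and the \textbf{Coxeter group} $W_\Gamma$ is its quotient by the squares of the generators. A subset of $S$ is \textbf{spherical} if it generates a finite subgroup of $W_\Gamma$. We say that $\Gamma$ and $A_\Gamma$ are \textbf{large-type} if no label is $2$, \textbf{even} if all labels are even, and \textbf{$2$-dimensional} if spherical subsets have at most two elements.

The \textbf{isomorphism problem} asks when two graphs define isomorphic Artin groups. Brady, McCammond, M\"uhlherr and Neumann \cite{BMMN} showed that a \textbf{diagram twist} (see Section 2.1) changes neither $A_\Gamma$ nor $W_\Gamma$. Twists account for all isomorphisms in the cases solved so far. These include right-angled groups \cite{Dro}, spherical groups \cite{Par}, spherical and affine groups taken together \cite{HNRSV}, and large-type groups. The last case is a theorem of Vaskou \cite{Vas}, which is our starting point. Martin and Vaskou \cite{MV} later showed that only one of the two groups needs to be assumed large-type.

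For $2$-dimensional groups, several invariants of the graph have been recovered from the group \cite{Vas,MV,Sar}, but the problem has remained open. Blasco-Garc\'ia and Paris \cite{BGP} conjectured that two even Artin groups are isomorphic only if their graphs are; see \cite{BGP,ELM} for partial results. Jones, Mangioni and Sartori \cite{JMS} proved a combination theorem for the isomorphisms that preserve the conjugates of the generators. On the Coxeter side, Fioravanti \cite{Fio} has recently proved M\"uhlherr's twist conjecture.

\subsection{Main results.}

Two questions from Charney's list \cite{ChaP} have guided the subject. Both were answered positively for large-type groups in \cite{Vas}.

\medskip
\noindent\textbf{Problem 1.} Does $A_\Gamma\cong A_{\Gamma'}$ imply that $\Gamma$ and $\Gamma'$ are twist-equivalent?

\smallskip
\noindent\textbf{Problem 2.} Does $A_\Gamma\cong A_{\Gamma'}$ imply that $W_\Gamma\cong W_{\Gamma'}$?
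\medskip

Following Charney \cite{Cha}, we call $\Gamma$ \textbf{locally reducible} if it has no triangle labelled $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. This class contains all $2$-dimensional graphs, hence all large-type graphs. It also contains every graph without the label $3$.

Our classification involves one more move. Suppose that all the edges at some vertex are labelled $2$, and let $L$ be the set of its neighbours. A \textbf{slide} cuts $\Gamma$ along $L$ and glues the parts back using permutations of $L$, subject to a condition that can be checked in the symmetric group of $L$ (Definition \ref{DefSlide}).

\begin{thmA}
Let $\Gamma$ be locally reducible and let $\Gamma'$ be any labelled graph. Then $A_\Gamma\cong A_{\Gamma'}$ if and only if $\Gamma$ and $\Gamma'$ are related by a finite sequence of twists and slides. This can be decided algorithmically.
\end{thmA}

For several families, slides have no effect:

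\begin{thmB}
Suppose that $\Gamma$ is $2$-dimensional, or even, or locally reducible with every vertex on an edge labelled at least $3$. Then for any labelled graph $\Gamma'$,
$$A_\Gamma\cong A_{\Gamma'}\iff \Gamma\text{ and }\Gamma'\text{ are twist-equivalent}.$$
When $\Gamma$ is even, this happens if and only if $\Gamma\cong\Gamma'$.
\end{thmB}

This extends the main theorem of \cite{Vas} to all $2$-dimensional Artin groups, and it proves the conjecture of Blasco-Garc\'ia and Paris. However, slides cannot be removed from Theorem A (Example \ref{ExLocRed}). In fact, the answer to both problems is negative in general:

\begin{thmC}
Let $L=\{l_1,l_2,l_3,l_4\}$ and let $\Gamma$ be the union of the complete graphs on
$$L\cup\{x,y,p\},\qquad L\cup\{u,w\},\qquad L\cup\{v\}.$$
Label the edges $xl_1$, $xl_2$, $xp$, $yl_3$, $yl_4$, $ul_2$, $ul_3$, $wl_1$ by $3$, and the other edges by $2$. Let $\Gamma'$ be obtained by exchanging the labels of $wl_1$ and $wl_4$. Then $A_\Gamma\cong A_{\Gamma'}$, but $W_\Gamma\not\cong W_{\Gamma'}$. In particular, $\Gamma$ and $\Gamma'$ are not twist-equivalent.
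\end{thmC}

Theorem C does not contradict \cite[Conjecture 8.2]{BMMN}, which only concerns isomorphisms that preserve the set of conjugates of the generators.

\subsection{Strategy.}

As in \cite{Vas}, we recognise dihedral subgroups through their centralisers and then pass to Coxeter groups. Call an edge \textbf{large} if its label is at least $3$. The first half of the proof is the following.

\begin{thmD}
Let $A_\Gamma\cong A_{\Gamma'}$, with $\Gamma$ and $\Gamma'$ locally reducible. Then there are an isomorphism $\varphi:A_\Gamma\to A_{\Gamma'}$ and a bijection $e\mapsto e'$ between the large edges, such that each pair $\varphi(e)$ is conjugate to $e'$ or to $e'^{-1}$.
\end{thmD}

We work in the Deligne complex, which is CAT(0) by \cite{Cha} but has arbitrary dimension. We control its flats by developing them into the Davis complex. This reduces the study of dihedral subgroups to the three Euclidean triangle groups, where they were classified in \cite{Vas}.

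The second half deals with the generators that lie on no large edge. These cannot be characterised algebraically, but each is the stable letter of an HNN extension, and we compare the Bass--Serre trees. Slides appear at this stage. They are assembled from slide moves of graphs of groups \cite{For}, and they rest on the familiar fact that generating tuples of a group can become Nielsen equivalent when a trivial entry is added. Once all generators are in place, we conclude with the theorem of \cite{Fio}. That preprint is used for Theorems A and B only.

\subsection{Additional results.}

The reason that $\Gamma'$ can be arbitrary in Theorem A is the following.

\begin{thmE}
If $\Gamma$ is locally reducible and $A_{\Gamma'}$ embeds in $A_\Gamma$, then $\Gamma'$ is locally reducible.
\end{thmE}

We also point out that the isomorphism in Theorem D has to be chosen. The $(2,4,4)$ triangle group has an automorphism, known from \cite{CC}, that sends a dihedral parabolic subgroup to a non-parabolic one (Section 4.2). Hence \cite[Corollary 4.18]{Vas}, which states that isomorphisms of $2$-dimensional Artin groups preserve dihedral parabolic subgroups, needs an exception for these triangles. This does not affect large-type groups, and we do not use that statement.

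Our methods leave the following open.

\medskip
\noindent\textbf{Question.} Does Theorem A hold for all labelled graphs?

\bigskip
\textbf{Organisation of the paper:} Section 2 contains the background. In Section 3 we describe centralisers and prove Theorem E. Section 4 is devoted to Theorem D. In Section 5 we define slides and prove Theorems A, B and C. The proof of Theorem C only needs Sections 5.1 and 5.3.

\section{Preliminaries.}

\subsection{Parabolic subgroups and twists.}

An \textbf{Artin generating set} of a group $A$ is the image of the vertex set under an isomorphism $A_\Gamma\to A$. Fix one, call it $S$, and let $W$ be the Coxeter quotient. We write $C(g)$ for the centraliser of $g$ in $A$, and $Z(H)$ for the centre of a group $H$.

For $T\subseteq S$, the subgroup $A_T=\langle T\rangle$ is the Artin group of the induced subgraph, and $A_T\cap A_U=A_{T\cap U}$ \cite{vdL}. The conjugates of these subgroups are the \textbf{parabolic subgroups}, and the conjugates of elements of $S$ are the \textbf{reflections}.

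Let $T^\perp$ be the set of vertices joined to every element of $T$ by an edge labelled $2$, and put
$$G_T=A_{T\cup T^\perp}=A_T\times A_{T^\perp}.$$
We say that $T$ and $U$ are \textbf{orthogonal} if $U\subseteq T^\perp$. The parts of the finest partition of $T$ into pairwise orthogonal sets are its \textbf{factors}, and the subgroups they generate are the factors of $A_T$. A set with one factor is \textbf{irreducible}. Thus $\Gamma$ is locally reducible exactly when the factors of every spherical set are single vertices and large edges.

A \textbf{Euclidean triangle} is a triangle labelled $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. A vertex is \textbf{right-angled} if it lies on no large edge.

The next lemma is implicit in the work of Blufstein and Paris.

\begin{lemma}\label{LemBP}
If $gA_Ug^{-1}\subseteq A_T$, then there is $h\in A_T$ with $(hg)U(hg)^{-1}\subseteq T$. In particular, no parabolic subgroup is conjugate to a proper subgroup of itself.
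\end{lemma}

\begin{pf}
Let $w\in W$ be the image of $g$, and let $g_0$ be the positive lift of the shortest element of $W_TwW_U$. By the proof of \cite[Lemma 2.2]{BP}, we have $g_0Ug_0^{-1}\subseteq T$. Hence $g=h_1\beta g_0$ with $h_1\in A_T$ and $\beta\in\ker(A\to W)$. By \cite[Lemma 2.4]{BP}, there is $h_2\in A_T$ such that $\beta x\beta^{-1}=h_2xh_2^{-1}$ whenever $x$ and $\beta x\beta^{-1}$ both lie in $A_T$. Take $h=(h_1h_2)^{-1}$.
\end{pf}

Suppose that $S=J\sqcup J^\perp\sqcup Y_1\sqcup Y_2$, where $J$ is irreducible and spherical and no edge joins $Y_1$ to $Y_2$. Conjugating $Y_2$ by the Garside element of $A_J$ gives a new Artin generating set with the same Coxeter quotient \cite{BMMN}. The resulting change of graph is a \textbf{twist}. We always consider graphs up to isomorphism.

\begin{thm}[\cite{Fio}]\label{ThmFio}
Let $S,S'$ be Coxeter generating sets of a group $W$. If every spherical subset of $S$ with at most two elements is conjugate to a subset of $S'$, then the two graphs are twist-equivalent.
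\end{thm}

We will use the following operation. Suppose that $S=U_1\cup U_2$, with no edge between $U_1\setminus U_2$ and $U_2\setminus U_1$, and that $g\in A_{U_1}$ conjugates $U_1\cap U_2$ to a subset of $U_1$. Since $A$ is the amalgam of $A_{U_1}$ and $A_{U_2}$ over their intersection, $U_1\cup gU_2g^{-1}$ is again an Artin generating set. We call it a \textbf{regluing} of $S$. By Theorem \ref{ThmFio}, its graph is twist-equivalent to $\Gamma$.

\subsection{Dihedral Artin groups.}

Let $e=\{a,b\}$ be a large edge with label $m$. The group $P=A_e$ is a \textbf{dihedral Artin group}. Its centre is generated by a proper power $z_e$ of $y=ab$. For a single vertex we put $z_{\{s\}}=s$. The quotient $\overline P=P/Z(P)$ is
\begin{align*}
\langle x\rangle*\langle y\rangle&\cong \Z/2*\Z/m &&\text{if } m=2k+1, \text{ where } x=y^ka,\\
\langle a\rangle*\langle y\rangle&\cong \Z*\Z/k &&\text{if } m=2k.
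\end{align*}
So $\overline P$ determines $m$. In $\overline P$, non-trivial elements have cyclic centralisers and non-trivial normal subgroups have trivial centralisers. The images of $a$ and $b$ have infinite order and are not proper powers.

\begin{lemma}\label{LemPair}
Let $r_1,r_2\in P$ be reflections or inverses of reflections. If an automorphism of $\overline P$ sends $(\bar a,\bar b)$ to $(\bar r_1,\bar r_2)$, then $\{r_1,r_2\}$ is conjugate in $P$ to $e$ or $e^{-1}$.
\end{lemma}

\begin{pf}
The exponent sum of $z_e$ is at least $4$, so the set of reflections and their inverses injects into $\overline P$. We can therefore work in $\overline P$.

Let $m$ be odd. Up to conjugation, the automorphism fixes $x$ and sends $y$ to some $y^j$. The image $y^{-kj}x$ of $a$ is conjugate to $a^{\pm1}$ only if $y^j=y^{\pm1}$. These two outer classes are those of the identity and of the inversion of both generators.

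Let $m$ be even. Up to conjugation, the automorphism is $y\mapsto y^j$, $a\mapsto a^{\pm1}y^i$. After exchanging or inverting the generators, the image of $a$ is conjugate to $a$, hence equal to $a$. The image $a^{-1}y^j$ of $b$ is then conjugate to $a^{-1}$ or to $b=a^{-1}y$, which forces $y^j=y$.
\end{pf}

\subsection{The Deligne complex.}

Until the end of Section 4, $\Gamma$ is locally reducible. We recall the Moussong metric \cite{CD} in this case.

For a vertex $s$, let $K_{\{s\}}$ be a unit segment $[o,v_s]$. For a large edge $e=\{s,t\}$ with label $m$, let $K_e$ be the Euclidean kite $o\,v_s\,v_e\,v_t$ with right angles at $v_s,v_t$ and angle $\pi/m$ at $v_e$. Its angle at $o$ is obtuse. For $U$ spherical, the \textbf{block} $K_U$ is the product of these shapes over the factors of $U$. Let $K$ be the union of the blocks. The \textbf{mirror} of $s$ consists of the points whose coordinate in the factor containing $s$ is $v_s$, or lies on $[v_s,v_e]$.

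The \textbf{Deligne complex} is $X=(A\times K)/\!\sim$, where $(g,p)\sim(h,p)$ if $g^{-1}h$ lies in the subgroup generated by the $s$ whose mirror contains $p$. The \textbf{Davis complex} $\Sigma$ is obtained in the same way from $W$.

The \textbf{type} of a point is its image in $K$. Its \textbf{support} is the smallest $U$ such that $K_U$ contains its type. The support of a subset is the union of the supports of its points. The points with support in $T$ form the disjoint union of the translates $gX_T$, for $gA_T\in A/A_T$, where $X_T$ is the Deligne complex of $A_T$. Moreover $X_{T\cup T^\perp}=X_T\times X_{T^\perp}$.

\begin{thm}[{\cite[Theorem 3.2, Lemma 5.1]{Cha}}]
The complex $X$ is CAT(0), and each $X_T$ is convex in $X$.
\end{thm}

The same statements are classical for $\Sigma$. Every element of $A$ is elliptic or hyperbolic \cite{Bri}, and we use the properties of axes and minsets from \cite[II.6]{BH}. As $X$ is contractible, the $K(\pi,1)$ conjecture holds for $A$ \cite{CD}. By \cite{JS}, it follows that $Z(A_T)$ is free abelian on the elements $z_U$, where $U$ runs over the spherical factors of $T$.

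\begin{lemma}\label{LemElliptic}
(1) An elliptic element $g$ lies in a smallest spherical parabolic subgroup $P_g$. We have $\Fix(g)=\Fix(P_g)$, and $P_{g^n}=P_g$ for $n\neq0$. The group $C(g)$ normalises $P_g$ and permutes its factors. In particular, $C(r^n)=C(r)$ for a reflection $r$.

(2) For a large edge $e$, both $A_e$ and $[A_e,A_e]$ have fixed set $\{v_e\}\times X_{e^\perp}$. The analogous statement holds in $\Sigma$.
\end{lemma}

\begin{pf}
(1) In a spherical Artin group, parabolic subgroups are closed under intersections and under taking roots \cite{CGGW}. We argue along a geodesic, in the spirit of \cite{MW}. Let $P$ be a spherical parabolic subgroup of least rank containing $g$, let $p$ be a point with stabiliser $P$, and let $q\in\Fix(g)$. Along $[p,q]$ we meet a finite sequence of stabilisers. They all contain $g$, and consecutive ones are nested.

Suppose that one of them contains $P$ and that the next one is smaller. By Lemma \ref{LemBP} and \cite{CGGW}, the smaller one meets $P$ in a parabolic subgroup. That subgroup contains $g$, so it equals $P$. By induction $P$ fixes $q$. This gives the first two assertions, and the others follow from \cite{CGGW} and Lemma \ref{LemBP}.

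(2) Every spherical set containing $e$ lies in $e\cup e^\perp$. So $X_e\times X_{e^\perp}$ is a neighbourhood of $\{v_e\}\times X_{e^\perp}$. In $X_e$ the two groups fix only $v_e$. The result follows because fixed sets are connected.
\end{pf}

We record three consequences of (2).
\begin{itemize}
\item $G_e$ is the normaliser of $[A_e,A_e]$. It contains $C(g)$ whenever $A_e$ is a factor of $P_g$.
\item A conjugate of $A_e$ is determined by its commutator subgroup, and it determines $e$.
\item Two distinct large edges $e,f$ are orthogonal as soon as conjugates of $[A_e,A_e]$ and $[A_f,A_f]$ have a common fixed point. The same holds in $W$.
\end{itemize}

\section{Centralisers.}

\subsection{Parallel lines.}

The \textbf{essential support} of a geodesic line is the union of the non-spherical factors of its support. It is non-empty, because $X_T$ is bounded when $T$ is spherical.

\begin{lemma}\label{LemParallel}
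In $X$ and in $\Sigma$, parallel lines have the same essential support.
\end{lemma}

\begin{pf}
We treat $X$; the argument for $\Sigma$ is identical. For $s\in S$, define $\delta_s$ on each block $K_U$ as the distance to the face $K_{U\setminus\{s\}}$. These functions agree on common faces, because kites are obtuse at $o$. They give a $1$-Lipschitz function on $X$, which is therefore the distance to the union of the translates of $X_{S\setminus\{s\}}$. Choose $0<\varepsilon_0<1$ so that, for every $s$, distinct translates are more than $2\varepsilon_0$ apart.

By the flat strip theorem, we only need to consider parallel lines $\ell,\ell'$ at distance less than $\varepsilon_0$. By symmetry, it is enough to show that each $s\in\supp(\ell')\setminus\supp(\ell)$ lies in a spherical factor of $\supp(\ell')$.

The line $\ell$ lies in a translate of $X_{S\setminus\{s\}}$. Along $\ell'$, the distance to this translate is convex, bounded and equal to $\delta_s$. So $\delta_s$ has a constant value $\varepsilon\in(0,1)$ on $\ell'$. In particular, $s$ is in the support of every point of $\ell'$.

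If $\{s\}$ is a factor of $\supp(\ell')$, we are done. Otherwise some $t\in\supp(\ell')$ does not commute with $s$, and then $e=\{s,t\}$ is a large edge. Let $I\subseteq\ell'$ be a maximal open interval of points whose support contains $t$. Up to translation $\overline I\subseteq X_e\times X_{e^\perp}$, and its projection $\gamma$ to $X_e$ is a geodesic of constant speed.

Suppose that $I$ has an endpoint. Then $\gamma$ is not constant, and it ends on a copy of $[o,v_s]$ at distance $\varepsilon$ from $o$. Near that point $\delta_s$ is the distance to $o$, because the kite is obtuse. This distance is not constant on any segment, a contradiction. Hence $I=\ell'$, and $e$ is a factor of $\supp(\ell')$.
\end{pf}

A line with essential support $T$ lies in a translate of $X_{T\cup T^\perp}$. So the next statement applies to a conjugate of any hyperbolic element.

\begin{coro}\label{CoroAxis}
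Suppose that $g$ has an axis in $X_{T\cup T^\perp}$ with essential support $T$. Then $C(g)\subseteq G_T$. The coordinate of $g$ in $A_{T^\perp}$ is elliptic. For each factor $T_i$ of $T$, its coordinate in $A_{T_i}$ has an axis with support $T_i$.
\end{coro}

\begin{pf}
The minset of $g$ is connected, and its support lies in $T\cup T^\perp$ by Lemma \ref{LemParallel}. So it is contained in $X_{T\cup T^\perp}$. It is preserved by $C(g)$, whence $C(g)\subseteq G_T$. For the rest, project the axis to the factors of $X_{T^\perp}\times\prod X_{T_i}$.
\end{pf}

\begin{coro}\label{CoroRoots}
If a parabolic subgroup contains $g^n$ for some $n\neq0$, then it contains $g$.
\end{coro}

\begin{pf}
Let $g^n\in A_U$. If $g$ is elliptic, then $\Fix(g)=\Fix(g^n)$ meets $X_U$, so $g\in A_U$. Otherwise $g^n$ has an axis in $X_U$, with essential support $T\subseteq U$. After conjugating by an element of $A_U$, Corollary \ref{CoroAxis} gives $g=g_1g_0$ with $g_1\in A_T$ and $g_0\in A_{T^\perp}$ elliptic. Then $g_0^n\in A_U$, and the first case applies to $g_0$.
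\end{pf}

If $t$ is a neighbour of $s$, then a power of $st$ commutes with $s$. So a subgroup that is closed under roots and contains $C(s)$ also contains all the neighbours of $s$.

\subsection{Flats.}

\begin{lemma}\label{LemFlat}
Let $S$ be irreducible, and let $g$ have an axis with support $S$. If $C(g)$ contains a non-abelian free group, then $S$ is a Euclidean triangle.
\end{lemma}

\begin{pf}
We find a periodic flat in $X$ and transfer it to $\Sigma$.

\step{Step 1: Finding a flat.} Let $h\in C(g)$ be elliptic. If $P_h$ had a dihedral factor, then $g$ would lie in a conjugate of some $G_e$. It would then have an axis with support in $e\cup e^\perp\neq S$, contradicting Lemma \ref{LemParallel}. So $h$ is conjugate to a product of powers of commuting generators.

Let $M$ be the free abelian group on the reflections of $W$. The standard homomorphism $A\to M\rtimes W$, $s\mapsto(s,s)$, kills no non-trivial such product. Take a free group $F_2\leq[C(g),C(g)]$. If all its elements were elliptic, it would embed in $M\rtimes W$. Its image in $W$ would be a torsion group, hence finite, as $W$ is virtually torsion-free. This is absurd, so $F_2$ contains a hyperbolic element $h$.

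Write the minset of $g$ as $Y\times\R$. Being a product of commutators, $h$ acts trivially on $\R$, so it has an axis in $Y$. We obtain a flat plane $F$ that contains an axis of $g$ and on which $\langle g,h\rangle$ acts cocompactly.

Every line of $F$ has support $S$. Indeed, if its essential support is $T$, then $S=\supp(F)\subseteq T\cup T^\perp$ by Lemma \ref{LemParallel}, so $T=S$. It follows that no segment of $F$ is fixed by a conjugate of some $A_e$. For $\Fix(A_e)$ has the product neighbourhood $X_e\times X_{e^\perp}$, so a line that meets it in a segment stays in it.

\step{Step 2: Developing the flat.} Call a map from an open subset of $F$ to $\Sigma$ a \textbf{chart} if it preserves types and is locally an isometric embedding. We show that charts exist near each $p\in F$.

Let $U$ be the set of generators whose mirror contains the type of $p$. Let $U_1,\dots,U_n$ be its factors, and let $K^U$ be the intersection of these mirrors. Near $p$, and near a point of $\Sigma$ of the same type, the two complexes are respectively modelled on
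$$Y_1\times\cdots\times Y_n\times K^U\qquad\text{and}\qquad \R^{U_1}\times\cdots\times\R^{U_n}\times K^U.$$
Here $Y_i$ is a cone, and $p$ projects to its apex. It is a union of half-lines if $U_i$ is a vertex. It is a union of sectors of angle $\pi/m$ if $U_i$ is an edge labelled $m$.

Let $D\subseteq F$ be a small disc around $p$. Move two points of $D$ with the same velocity. The distances between their projections to the factors are convex functions whose squares have constant sum, so they are constant. The pseudo-metric induced on $D$ by each factor therefore comes from a seminorm (compare \cite{FL}). Thus the image of $D$ in $Y_i$ is the apex, a segment through the apex, or a flat neighbourhood of the apex in a plane.

If $U_i$ is a vertex, this image embeds in $\R$ preserving types. If $U_i$ is an edge, Step 1 excludes the first two possibilities. The image then meets exactly $2m$ sectors, and it embeds in $\R^2$ preserving types. The product of these embeddings is a chart on $D$.

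Now take two charts near $p$. After translating one of them, they agree at $p$. Their coordinates in $K^U$ are determined by types. Their coordinates in $\R^U$ are linear maps $\lambda_1,\lambda_2$ with $\lambda_2(\xi)\in W_U\lambda_1(\xi)$ for all $\xi$. A plane is not a finite union of lines, so $\lambda_2=w\lambda_1$ for a single $w\in W_U$. Linearity also shows that charts on a connected open set coincide once they agree on a non-empty open subset.

Charts can therefore be continued uniquely along paths. As $F$ is simply connected, there is a chart $f:F\to\Sigma$, unique up to the action of $W$. It is an isometric embedding because $\Sigma$ is CAT(0).

\step{Step 3: Conclusion.} By uniqueness, $f\circ g$ and $f\circ h$ are $W$-translates of $f$. So the stabiliser of $f(F)$ in $W$ acts on it properly and cocompactly, and contains a copy of $\Z^2$ acting by translations.

By Krammer's theorem \cite[Theorem 6.8.2]{Kra}, a finite-index subgroup of this $\Z^2$ is conjugate into some $W_I$, where $I$ is either reducible, or irreducible affine of rank at least $3$. Some line of $f(F)$ is then parallel to a line with support in $I$. Lemma \ref{LemParallel} gives $I=S$, so $S$ is affine of rank at least $3$. An irreducible affine set of rank at least $4$ contains an irreducible spherical triple. Hence $S$ is a Euclidean triangle.
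\end{pf}

\subsection{Algebraic description of centralisers.}

\begin{prop}\label{PropCent}
Let $z\in A$. Up to conjugating $z$, there are pairwise orthogonal irreducible sets $T_1,\dots,T_k$ such that, with $T_0=(T_1\cup\dots\cup T_k)^\perp$,
$$z=z_0z_1\cdots z_k\quad\text{and}\quad C(z)=C_0\times C_1\times\cdots\times C_k.$$
Here $z_i\in A_{T_i}$, and $C_i$ is the centraliser of $z_i$ in $A_{T_i}$. Moreover:

(1) Every root of $z_0$ in $C_0$ is central in $C_0$.

(2) For $i\geq1$, the element $z_i$ has infinite order. If $C_i$ contains a non-abelian free group, then either $T_i$ is a large edge and $C_i=A_{T_i}$, or $T_i$ is a Euclidean triangle and $z_i$ is hyperbolic.
\end{prop}

\begin{pf}
If $z$ is hyperbolic, apply Corollary \ref{CoroAxis} and take the factors of the essential support as the first sets $T_i$. Let $z'$ be the remaining elliptic coordinate, or put $z'=z$ if $z$ is elliptic. Conjugate so that $P_{z'}$ is standard, and add the large edges defining its dihedral factors to the list. The product decomposition follows from Lemma \ref{LemElliptic}.

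The group $P_{z_0}$ is free abelian and contains all the roots of $z_0$. So $z_0$ has at most one $n$-th root for each $n$, which gives (1). Point (2) follows from Lemma \ref{LemFlat}, and from the fact that non-central elements of a dihedral Artin group have abelian centralisers.
\end{pf}

\begin{thm}\label{ThmE} \textbf{(Theorem E)}
The group $A$ contains no Artin group of type $A_3$, $B_3$ or $H_3$.
\end{thm}

\begin{pf}
Let $H=\langle a,b,c\rangle$ be such a subgroup, with $ab=ba$. Its centre is generated by a power $z$ of $abc$. Apply Proposition \ref{PropCent} to $z$, and let $N_i$ be the kernel of the projection $H\to C_i$. The image of $abc$ in $C_0$ is central, so $[H,H]\subseteq N_0$.

Let $i\geq1$. The group $H$ contains both $F_2$ and $\Z^3$, while $2$-dimensional Artin groups contain no $\Z^3$ \cite{CD}. Hence $N_i\neq1$. Since $z_i$ has infinite order, $N_i$ is not central, so $N_i\cap[H,H]\neq1$.

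The subgroups $N_i\cap[H,H]$ thus embed as infinite normal subgroups of $H/Z(H)$, and their intersection is trivial. So $H/Z(H)$ has a normal subgroup that is a direct product of two infinite groups. But $H/Z(H)$ is acylindrically hyperbolic \cite{CW}, and such groups have no normal subgroup of this kind \cite[Corollaries 1.5 and 7.3]{Osi}.
\end{pf}

\section{Matching the dihedral Artin subgroups.}

In this section $S$ and $S'$ are two locally reducible Artin generating sets of $A$. Primed sets are subsets of $S'$, and $W'$ is the Coxeter quotient defined by $S'$.

\subsection{Classical and exotic subgroups.}

We use Vaskou's classification for the three Euclidean triangle groups only.

\begin{thm}[{\cite[Section 4.1]{Vas}}]\label{ThmVas}
Let $T$ be a Euclidean triangle, and let $z$ be a hyperbolic element generating the centre of a dihedral Artin subgroup of $A_T$. For a suitable naming $T=\{a,b,c\}$, the centraliser of $z$ in $A_T$ is conjugate to $E=\langle s,x\rangle$, where:
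$$\begin{array}{c|cccc}
(m_{ab},m_{ac},m_{bc})&(3,3,3)&(2,4,4)&(2,3,6)&(2,3,6)\\ \hline
(s,x)&(b,abc)&(c,acb)&(b,cbcac^{-1})&(c,acbcb)
\end{array}$$
In each case $E$ is a dihedral Artin group with centre $\langle x^2\rangle$, and it is the centraliser of $x^2$ in $A_T$.
\end{thm}

In the plane reflection group $W_T$, the image of $x$ is a glide reflection. Its square is a non-trivial translation parallel to the mirror of $s$.

As in \cite{Vas}, we call the conjugates of these groups $E$ \textbf{exotic}, and the conjugates of the groups $A_e$ \textbf{classical}. For a subgroup $P$ of either kind, let $G_P$ be the centraliser of $Z(P)$. By Lemma \ref{LemElliptic} and Corollary \ref{CoroAxis}, we have $G_P=P\times P^\perp$. Here $P^\perp$ is the corresponding conjugate of $A_{T^\perp}$ or $A_{e^\perp}$.

\begin{defi}
Let $P$ be classical or exotic for $S$, and let $P'$ be classical or exotic for $S'$. They \textbf{match} if $G_P=G_{P'}$ and $[P,P]=[P',P']$.
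\end{defi}

When both are classical, the second condition implies the first. Suppose that $P$ and $P'$ match, and put $G=G_P$. The double centraliser of $[P,P]$ in $G$, and the quotient of $G$ by the centraliser of $[P,P]$, give respectively
$$P\,Z(G)=P'Z(G)\qquad\text{and}\qquad \overline P=\overline{P'}.$$

\begin{prop}\label{PropMatch}
Every $S'$-classical subgroup $P'$ matches an $S$-classical subgroup, or an $S$-exotic subgroup of type $(2,4,4)$.
\end{prop}

\begin{pf}
Let $z$ generate $Z(P')$, and decompose $G=C(z)=P'\times P'^\perp$ as $C_0\times\dots\times C_k$ with respect to $S$. The images of the $C_i$ in $\overline{P'}$ are commuting normal subgroups that generate it. So one factor $C_i$ surjects, and the others commute with $P'$. As $z$ has a non-central root in $P'$, Proposition \ref{PropCent}(1) gives $i\neq0$.

The coordinates of $P'$ in the other factors are central, so $[P',P']\subseteq[C_i,C_i]$. The projection $P'\to C_i$ is injective, because its kernel lies in $\langle z\rangle$ and $z_i$ has infinite order. By Proposition \ref{PropCent}(2) and Theorem \ref{ThmVas}, the group $P=C_i$ is classical or exotic.

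The image of $P'$ in $\overline P$ is normal and non-trivial. So $P'^\perp$ has trivial image, that is, it commutes with $P$. Thus $P\subseteq P'\times Z(P'^\perp)$, and $[P,P]=[P',P']$. We have $G\subseteq G_P$. Conversely $G_P$ normalises $[P',P']$, so $G_P\subseteq G$. Hence $P$ and $P'$ match.

Suppose that $P=E\leq A_T$ is exotic. The group $G=E\times A_{T^\perp}$ is $S'$-parabolic, so $E$ is closed under roots in $A_T$ by Corollary \ref{CoroRoots}. We show that this fails in two of the three types.

In type $(3,3,3)$, put $x_1=abc$, $x_2=bac$ and $h=abac=babc$. Then
$$h^3=ab\,(cac)\,b\,(cac)\,bac=abca\,(bcb)\,acbac=x_1^2x_2^2.$$
Exchanging $a$ and $b$ gives $h^3=x_2^2x_1^2$. In type $(2,3,6)$, put $x_1=a(cbcac^{-1})a^{-1}$ and $x_2=acbcb$. Then $x_1^2=acbcbc=x_2c$, which commutes with $x_2^2$.

In both types $x_1^2$ and $x_2^2$ commute, and up to conjugation $E$ is the centraliser of one of them, say $x_i^2$. So $E$ contains the other one, $x_j^2$. It does not contain $x_j$, because a glide reflection only commutes with the translations parallel to its axis.
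\end{pf}

\begin{lemma}\label{LemEscape}
Let $P$ match an $S'$-classical subgroup $P'$. Let $h\in P$ be such that $C(h)\not\subseteq G_P$, and such that $\bar h\in\overline P$ has infinite order and is not a proper power. Then $h=r^{\pm1}\zeta$, where $r\in P'$ is an $S'$-reflection and $\zeta\in Z(P'^\perp)$.
\end{lemma}

\begin{pf}
Write $h=h_1\zeta$ with $h_1\in P'$ and $\zeta\in Z(P'^\perp)$. This element is $S'$-elliptic. As $C(h)\not\subseteq G_{P'}$, the group $P'$ is not a factor of the smallest spherical $S'$-parabolic subgroup containing $h$. So $h_1$ is a power of a reflection. The assumption on $\bar h$ forces the exponent to be $\pm1$.
\end{pf}

\subsection{The $(2,4,4)$ triangles.}

Let $T=\{a,b,c\}$ with $m_{ab}=2$ and $m_{ac}=m_{bc}=4$. Put $d=(cacb)^{-1}$, so that the exotic subgroup is $E=\langle c,d\rangle$. The element $d$ commutes with $a$, and $(dc)^2=(acb)^{-2}$ commutes with $c$. Hence
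$$\theta:\quad a\mapsto a,\quad c\mapsto c,\quad b\mapsto d$$
defines an endomorphism of $A_T$. Its square is conjugation by $caca$. So $\theta$ is an automorphism, and it sends $A_{\{b,c\}}$ to $E$.

In $W_T$, the elements $d$ and $(acb)^2$ are non-trivial translations, parallel to the mirrors of $a$ and $c$ respectively. In particular $a\notin G_E$, and each $d(acb)^{2n}$ is hyperbolic. Corollary \ref{CoroAxis} then gives:
\begin{equation}\label{EqD}
\text{every } g\in d^{\pm1}Z(G_E)\text{ is hyperbolic and satisfies } C(g)\subseteq G_T.
\end{equation}

\begin{prop}\label{PropAllMatch}
After replacing $S$ by its image under an automorphism, every classical subgroup for either generating set matches a classical subgroup for the other.
\end{prop}

\begin{pf}
Matching induces a bijection between a set of large edges of $S$ and a set of large edges of $S'$. Choose the automorphism so that these sets are as big as possible, and suppose that the statement fails. Applying an automorphism to $S'$ amounts to applying its inverse to $S$, so the situation is symmetric. We may therefore assume that an $S'$-classical subgroup $P'$ matches the exotic subgroup $E=\langle c,d\rangle$ above. Note that all the elements of $E$ are then $S'$-elliptic.

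\step{Claim 1:} One of $A_{\{a,c\}}$ and $A_{\{b,c\}}$ matches no $S'$-classical subgroup.

\step{Proof of Claim 1:} Suppose that they match conjugates of $A_{e'_1}$ and $A_{e'_2}$. These edges are distinct. Lemma \ref{LemEscape} applies to $a$, $b$ and $c$, because $a$ commutes with $b$ and $c$ commutes with $(bc)^2$. So the images of $a,b,c$ in $W'$ have order at most $2$, and the image of $A_T$ in $W'$ is a quotient of $W_T$.

In this quotient the translation $d$ has finite order, so the quotient is finite. It fixes a point in the Davis complex of $W'$, which shows that $e'_1$ and $e'_2$ are orthogonal. Then the commutator subgroups of $A_{\{a,c\}}$ and $A_{\{b,c\}}$ have commuting conjugates. These have a common fixed point in $X$, so $\{a,c\}$ and $\{b,c\}$ are orthogonal. This is absurd, and Claim 1 follows.
\medskip

The elements $acb$ and $bca$ are conjugate, so exchanging $a$ and $b$ replaces $E$ by a conjugate. We may thus assume that $A_{\{b,c\}}$ matches no classical subgroup. After conjugating $S'$, it matches the exotic subgroup $E'=\langle c',d'\rangle$ of a $(2,4,4)$ triangle $T'$.

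\step{Claim 2:} Every neighbour of $b$ lies in $T\cup T^\perp$.

\step{Proof of Claim 2:} Apply Lemma \ref{LemEscape} to $d'$, with the roles of $S$ and $S'$ exchanged. We find an $S$-reflection of $A_{\{b,c\}}$ in $d'^{\pm1}Z(G_{E'})$. By \eqref{EqD} it is $S'$-hyperbolic, so it is not conjugate to $c$. After conjugating $S'$ by an element of $A_{\{b,c\}}$, this reflection is $b$. By \eqref{EqD} we have $C(b)\subseteq G_{T'}$. So $G_{T'}$ contains all the neighbours of $b$, and in particular $G_T\subseteq G_{T'}$. It remains to prove the reverse inclusion.

Lemma \ref{LemEscape} also gives an $S'$-reflection $r\in d^{\pm1}Z(G_E)$, and $C(r)\subseteq G_T$ by \eqref{EqD}. As $r\in G_{T'}$, Lemma \ref{LemBP} shows that $r$ is conjugate in $G_{T'}$ to an element of $T'\cup T'^\perp$. If $r$ were in $A_{T'^\perp}$, it would lie in
$$G_{E'}\cap G_T=G_{\{b,c\}}\cap G_T=A_{\{b,c\}}\times A_{T^\perp}.$$
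This is impossible, because the coordinate of $r$ in $A_T$ is hyperbolic. So $r$ is conjugate in $G_{T'}$ to a vertex of $T'$. That vertex is adjacent to all the other vertices of $T'\cup T'^\perp$. As $G_T$ is closed under roots, we obtain $G_{T'}\subseteq G_T$. This proves Claim 2.
\medskip

By Claim 2, $\theta$ extends to an automorphism of $A$ fixing $S\setminus\{b\}$, and $\{b,c\}$ is the only large edge at $b$. Passing to $\theta(S)$ replaces this unmatched edge by $\{d,c\}$, which matches $P'$. The other large edges are unchanged. This contradicts maximality.
\end{pf}

\subsection{Recovering the large edges.}

\begin{thm}\label{ThmD} \textbf{(Theorem D)}
After replacing $S$ by its image under an automorphism, there is a bijection $e\mapsto e'$ between the large edges of $S$ and $S'$ such that $e$ is conjugate to $e'$ or $e'^{-1}$.
\end{thm}

\begin{pf}
Apply Proposition \ref{PropAllMatch}, and let $P'_e$ be the $S'$-classical subgroup matching $A_e$. Call a vertex $s$ of a large edge $e$ \textbf{loose} if $C(s)\subseteq G_e$, and \textbf{pinned} otherwise. The neighbours of a loose vertex lie in $e\cup e^\perp$, so it is on no other large edge. The definition is therefore independent of $e$. The two ends of an odd edge $e$ are conjugate in $A_e$, so they are both loose or both pinned.

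\step{Step 1: The pinned vertices.} We arrange that each pinned vertex $s$ is an $S'$-reflection or the inverse of one, and lies in $P'_f$ for every large edge $f\ni s$.

Let $s\in e$ be pinned. By Lemma \ref{LemEscape} we have $s=r\zeta$, where $r^{\pm1}$ is an $S'$-reflection of $P'_e$ and $\zeta\in Z(P_e'^\perp)\subseteq Z(G_e)$. By Lemma \ref{LemElliptic}(1), a finite-index subgroup of $C(s)$ commutes with $r$, hence with $\zeta$. This has three consequences.
\begin{itemize}
\item We have $\zeta\in A_{e^\perp}$. Otherwise $C(\zeta)\subseteq G_e$, and then $C(s)\subseteq G_e$ by Corollary \ref{CoroRoots}.
\item For $u\in s^\perp$, the element $\zeta$ commutes with a power of $u$, hence with $u$.
\item If $f$ is another large edge at $s$, then $\zeta$ commutes with a power of $z_f$. So $\zeta\in G_f\cap A_{e^\perp}\subseteq A_{f^\perp}$, and $\zeta\in Z(G_f)$ by the previous point. Now $r=s\zeta^{-1}$ lies in $G_f$ and has non-trivial image in $\overline{P'_f}$. So $r\in P'_f$, by Lemma \ref{LemBP}.
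\end{itemize}

If $f=\{s,t\}$ is odd, conjugation by its Garside element gives a decomposition of $t$ with the same $\zeta$, and the argument repeats. Let $\Omega$ be the set of vertices joined to $s$ by paths of odd edges. We conclude that $\zeta$ lies in $A_{S\setminus\Omega}$, and commutes with the vertices of $\Omega$ and with their neighbours.

Multiplying each vertex of $\Omega$ by $\zeta^{-1}$ therefore defines an automorphism. It fixes the other generators and preserves every $[A_f,A_f]$, so the matching is unchanged. We do this for each such set $\Omega$ in turn.

\step{Step 2: The loose vertices.} Fix a large edge $e$, and conjugate $S'$ so that $P'_e=A_{e'}$. Put $G=G_e=G_{e'}$. Let $U$ be the union of the spherical factors $T$ of $e\cup e^\perp$ with $C(z_T)=G$. Write $G=A_U\times B$, where $B$ is the product of the other factors. Define $G=A_{U'}\times B'$ likewise.

If a central element of $G$ has a non-trivial coordinate in $A_U$, its centraliser is $G$. This follows from Lemma \ref{LemElliptic}(1) and Corollary \ref{CoroRoots}. So $Z(B)$ is generated by the elements of $Z(G)$ whose centraliser is not $G$. This description does not involve $S$, whence $Z(B)=Z(B')$.

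By Lemma \ref{LemBP}, the dihedral factors of $A_U$ are exactly the classical subgroups $P$ with $G_P=G$. So they match the dihedral factors of $A_{U'}$. It follows that
$$A_U\times Z(B)=A_UZ(G)=A_{U'}Z(G)=A_{U'}\times Z(B),$$
and therefore $G=A_{U'}\times B$. Comparing the ranks of the centres, we see that $A_U$ and $A_{U'}$ have the same number of cyclic factors.

Let $f\subseteq U$ be a large edge. The groups $A_f$ and $P'_f=A_{f'}$ have the same central quotient, hence the same label. There is an isomorphism $A_f\to A_{f'}$ that fixes the pinned vertices of $f$ and sends $f$ to a conjugate of $f'^{\pm1}$. This follows from Step 1 if at most one vertex is pinned, and from Step 1 and Lemma \ref{LemPair} otherwise.

Combine these isomorphisms with a bijection between the cyclic factors and with the identity of $B$. We get an automorphism of $G$. Each generator that it moves has its centraliser in $G$, so has all its neighbours in $e\cup e^\perp$. The automorphism therefore extends to an automorphism of $A$ fixing the remaining generators. It puts the large edges of $U$ in the required position and changes no other large edge. Repeating this finishes the proof.
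\end{pf}

\section{The isomorphism problem.}

\subsection{Slides.}

In this subsection $\Gamma$ is arbitrary. Let $L\subseteq S$, and let $R=\{v_1,\dots,v_r\}$ be a non-empty set of right-angled vertices with $v_j^\perp=L$. Suppose that
$$S\setminus R=S_1\cup\dots\cup S_k,$$
where each $S_i$ contains $L$, and the sets $S_i\setminus L$ are disjoint with no edges between them. Let $Q_i$ be the group of permutations of $L$ induced by conjugation by elements of $W_{S_i}$.

\begin{defi}\label{DefSlide}
A \textbf{state} is a tuple $(q_1,\dots,q_k;p_1,\dots,p_r)$ of permutations of $L$. Attach the group $q_iQ_iq_i^{-1}$ to the entry $q_i$, and the group $\langle p_j\rangle$ to the entry $p_j$. A \textbf{move} changes one entry, by
$$q_i\mapsto m\,q_i\,h\quad(h\in Q_i)\qquad\text{or}\qquad p_j\mapsto m\,p_j^{\pm1},$$
where $m$ lies in the group generated by the groups attached to the other entries.

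Suppose that $(q_1,\dots,q_k;1,\dots,1)$ can be reached from the trivial state by moves. For each $i$ and each $l\in L$, reattach at $q_i(l)$ all the edges joining $S_i\setminus L$ to $l$. We say that the new graph is obtained from $\Gamma$ by a \textbf{slide}.
\end{defi}

Moves are reversible, and hence so are slides. We now lift the moves to $A$. Put $\mathcal N=\{g\in A\mid gLg^{-1}=L\}$ and $\mathcal N_i=\mathcal N\cap A_{S_i}$, and let $\omega(g)$ be the permutation induced by $g\in\mathcal N$. If $ws=tw$ in $W$ with $s,t\in S$, the positive lift of $w$ satisfies the same equation. Hence $\omega(\mathcal N_i)=Q_i$.

Call a tuple $(g_1,\dots,g_k;t_1,\dots,t_r)$ of elements of $\mathcal N$ a \textbf{frame} if $A$ is obtained as follows: amalgamate the groups $g_iA_{S_i}g_i^{-1}$ over $A_L$, and form HNN extensions over $A_L$ with stable letters $t_j$. The standard frame is $(1,\dots,1;v_1,\dots,v_r)$. Moves on these tuples are defined as above, with $\mathcal N_i$ in place of $Q_i$.

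\begin{prop}\label{PropSlide}
Moves send frames to frames. If a frame satisfies $\omega(t_j)=1$ for all $j$, and is reached from the standard frame by moves, then
$$g_1S_1g_1^{-1}\cup\dots\cup g_kS_kg_k^{-1}\cup\{t_1,\dots,t_r\}$$
is an Artin generating set whose graph is a slide of $\Gamma$. Every slide arises in this way. In particular, slides do not change the Artin group.
\end{prop}

\begin{pf}
Consider a move, and let $B$ be generated by $A_L$ and by the vertex groups and stable letters of the other entries. Then $m\in B$ normalises $A_L$.

If the entry $g_i$ is moved, we have $A=B*_{A_L}g_iA_{S_i}g_i^{-1}$. This remains true when the second factor is conjugated by $m$. If $t_j$ is moved, then $A$ is an HNN extension of $B$ over $A_L$, and $mt_j^{\pm1}$ is another stable letter. So moves preserve frames.

When the $t_j$ commute with $L$, the presentation given by the frame is the Artin presentation of the graph reattached using $q_i=\omega(g_i)$. Finally, $\omega$ sends moves on frames to moves on states, and every move on states lifts.
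\end{pf}

\subsection{Solving the isomorphism problem.}

Let $S,S'$ be locally reducible Artin generating sets of $A$, with graphs $\Gamma,\Gamma'$. Let $V\subseteq S$ and $V'\subseteq S'$ be sets of right-angled vertices. We say that $S$ and $S'$ \textbf{agree outside} $(V,V')$ if the following hold up to conjugation and inversion:
\begin{itemize}
\item every element of $S\setminus V$ is an element of $S'\setminus V'$, and conversely;
\item every large edge of $S$ is a large edge of $S'$, and conversely.
\end{itemize}

\begin{prop}\label{PropMain}
If $S$ and $S'$ agree outside $(V,V')$, then $\Gamma$ and $\Gamma'$ are related by twists and slides.
\end{prop}

\begin{pf}
For $v\in V$, let $\chi_v:A\to\Z$ be the exponent sum of $v$. The $\chi_v$ form a basis of the group of homomorphisms to $\Z$ that vanish on $S\setminus V$. The $\chi_{v'}$ for $v'\in V'$ form another basis. So $|V|=|V'|$, and we argue by induction on this number.

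If $V=\emptyset$, then $S$ and $S'$ define the same Coxeter quotient, with the same reflections. To apply Theorem \ref{ThmFio}, we only need to consider commuting pairs $s,t\in S$. Such a pair lies in a maximal finite subgroup $W_U$, which after conjugation is also $W_{U'}$ for some $U'\subseteq S'$. The factors of this group are determined by its reflections. As $s$ and $t$ lie in different factors, they can be conjugated into $U'$ simultaneously.

Now let $V\neq\emptyset$. For $v\in V$, the group $A$ is an HNN extension of $A_{S\setminus\{v\}}$ over $A_{v^\perp}$. Let $\mathcal T_v$ be its Bass--Serre tree. Every $g$ with $\chi_v(g)\neq0$ is hyperbolic in $\mathcal T_v$. The stabiliser of the axis of $v$ is $\langle v\rangle\times A_{v^\perp}=C(v)$. Commuting hyperbolic elements have the same axis, so:
\begin{equation}\label{EqTree}
\text{if } g\in C(v)\text{ is hyperbolic in }\mathcal T_v,\text{ then } C(g)\subseteq C(v).
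\end{equation}

\step{Claim 1:} Let $u\in V$ be hyperbolic in $\mathcal T_{v'}$, where $v'\in V'$. Then either $A_{u^\perp}$ is conjugate into $A_{v'^\perp}$, or a conjugate of $v'$ lies in the centre of $C(u)$.

\step{Proof of Claim 1:} Conjugate $S'$ so that the axis of $u$ contains the edge with stabiliser $A_{v'^\perp}$. The group $C(u)$ acts on this axis by translations. If $A_{u^\perp}$ acts trivially, it lies in $A_{v'^\perp}$. Otherwise some $u^ng$, with $n\neq0$ and $g\in A_{u^\perp}$, fixes the axis pointwise. It then commutes with $v'$. By \eqref{EqTree} we get $v'\in C(u)$, and a second use of \eqref{EqTree} gives $C(u)\subseteq C(v')$. This proves Claim 1.

\step{Case 1:} Up to exchanging $S$ and $S'$, a conjugate of some $v'\in V'$ lies in the centre of $C(u)$ for some $u\in V$.
\medskip

Conjugate $S'$ so that $v'$ itself is central in $C(u)$. Since $\sum_{v\in V}\chi_{v'}(v)\chi_v(v')=1$, there is $v\in V$ for which both numbers are non-zero. By the description of the centre of $C(u)=G_{\{u\}}$, the vertex $v$ is central in $C(u)$. So $v$ commutes with $v'$, and \eqref{EqTree} gives $C(v)=C(v')$. Call this group $G$.

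Let $U\subseteq V$ and $U'\subseteq V'$ be the sets of vertices whose centraliser is $G$. Write $G=A_U\times B=A_{U'}\times B'$, with $B$ and $B'$ standard. By \eqref{EqTree}, a central element with a non-trivial coordinate in $A_U$ has centraliser $G$. So $Z(B)$ is generated by two kinds of elements of $Z(G)$: those whose centraliser is not $G$, and those killed by $\chi_t$ for every $t\in V$. The same description holds for $Z(B')$.

Hence $Z(B)=Z(B')$, so that $G=A_{U'}\times B$ and $|U|=|U'|$. The neighbours of the vertices of $U$ lie in $G$. So there is an automorphism of $A$ that fixes $S\setminus U$ and sends $U$ to $U'$. The image of $S$ agrees with $S'$ outside $(V\setminus U,V'\setminus U')$, and we conclude by induction.

\step{Case 2:} We are not in Case 1.
\medskip

This assumption only involves the conjugacy classes of the elements of $V$ and $V'$, so it survives regluings. So does the conjugacy class of $A_{v^\perp}=C(v)\cap\ker\chi_v$.

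Among the subgroups $A_{v^\perp}$ and $A_{v'^\perp}$, choose one that is minimal for inclusion up to conjugacy. By symmetry it is $A_L$ with $L\subseteq S$. Let $R\subseteq V$ and $R'\subseteq V'$ consist of the vertices whose subgroup is conjugate to $A_L$. By Claim 1 and minimality, every element of $S\setminus R$ is elliptic in $\mathcal T_{v'}$ for all $v'\in R'$. So these $\chi_{v'}$ lie in the span of the $\chi_v$ with $v\in R$. The symmetric statement also holds, whence $|R|=|R'|\geq1$.

By Lemma \ref{LemBP}, each $v^\perp$ with $v\in R$ is conjugate to $L$. A right-angled vertex is conjugate to no other vertex. So $R$ is disjoint from $L$ and from all these sets $v^\perp$. Applying the retraction that kills $R$, we can choose the conjugators in $A_{S\setminus R}$. After regluings we thus have $v^\perp=L$ for all $v\in R$. In the same way, after regluing and conjugating $S'$, we have $A_{v'^\perp}=A_L$ for all $v'\in R'$.

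Now $A$ is a multiple HNN extension of $A_{S'\setminus R'}$ over $A_L$, with set of stable letters $R'$. Let $\mathcal T$ be its Bass--Serre tree. Its one-edge collapses are the $\mathcal T_{v'}$ with $v'\in R'$, so all the elements of $S\setminus R$ are elliptic in $\mathcal T$.

Perform further regluings of $S$ that keep $L$, $R$ and the equalities $v^\perp=L$, so that $S\setminus(L\cup R)$ has as many connected components as possible. Let $S_1,\dots,S_k$ be the unions of these components with $L$. If there are none, put $S_1=L$. Let $N$ be the normaliser of $A_L$, and let $N_i=N\cap A_{S_i}$.

\step{Claim 2:} Each $N_i$ fixes a point of $\mathcal T$.

\step{Proof of Claim 2:} We use the visual decompositions of Mihalik and Tschantz \cite{MT}. Two adjacent vertices of $S_i$ have a common fixed point in $\mathcal T$. Indeed, they either commute or form a large edge, and a large edge is conjugate into $A_{S'\setminus R'}$.

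Choose a finite subtree $Y\subseteq\mathcal T$ containing a fixed point for each vertex and each edge of $S_i$, and a vertex $y_0$ fixed by $A_L$. Label each vertex or edge $y$ of $Y$ with the set $S_y$ of elements of $S_i$ that fix it. This decomposes $A_{S_i}$ as a tree of groups $A_{S_y}$, whose edge groups are conjugate in $A$ into $A_L$. Collapse edges until each edge label is strictly smaller than the labels of its endpoints. The vertex groups are still elliptic in $\mathcal T$.

Suppose that $N_i\not\subseteq A_{S_{y_0}}$. In the Bass--Serre tree of this decomposition, $A_L$ then fixes more than the base vertex, so it fixes an edge at that vertex. Thus $A_L\subseteq gA_{S_\eta}g^{-1}$ for some edge $\eta$ at $y_0$ and some $g\in A_{S_{y_0}}$. By Lemma \ref{LemBP} this is an equality, and we may assume that $gS_\eta g^{-1}=L$.

Reglue $S$ by conjugating by $g$ the union of the labels beyond $\eta$. The new vertices are separated by $L$ from $S_{y_0}\setminus L$. The latter set is non-empty, because $|S_{y_0}|>|S_\eta|=|L|$. The number of components has increased, a contradiction. This proves Claim 2.
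\medskip

View $A$ as a graph of groups with central vertex $A_L$, leaves $A_{S_i}$, and one loop for each element of $R$. By Lemma \ref{LemBP}, an edge of the Bass--Serre tree that is fixed by $A_L$ has stabiliser exactly $A_L$. So $N$ acts on the fixed subtree of $A_L$ with the same quotient graph. The same reasoning applies to $\mathcal T$. We obtain two free product decompositions
$$N/A_L=H_1*\cdots*H_k*F(R)=H'*F(R'),$$
where $H_i=N_i/A_L$ and $H'=(N\cap A_{S'\setminus R'})/A_L$.

By Claim 2, each $H_i$ is conjugate into $H'$, which is malnormal. By the Kurosh theorem, $H'$ is the free product of one conjugate of each $H_i$ and a free group. Killing the $H_i$ and using $|R|=|R'|$, we see that this free group is trivial. So $N/A_L$ has an automorphism that restricts to a conjugation on each $H_i$ and sends $R$ to $R'$.

By the theorem of Fouxe-Rabinovitch (see \cite{Gil}), such an automorphism is a product of elementary ones. An elementary automorphism either conjugates one $H_i$ by an element of a factor, or replaces a free generator $t$ by $mt^{\pm1}$ with $m$ in another factor. (The theorem is usually stated for freely indecomposable factors. To reduce to that case, replace $H_i$ by $H_i\times\Z/2$ and project back.)

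By Lemma \ref{LemBP}, $\mathcal N_i$ surjects onto $H_i$. So this product lifts to a sequence of moves from the standard frame to a frame $(g_1,\dots,g_k;t_1,\dots,t_r)$, where $t_j\in A_Lv'_j$ and $R'=\{v'_1,\dots,v'_r\}$. Each $t_jv_j'^{-1}$ lies in $A_L\cap\mathcal N\subseteq g_1\mathcal N_1g_1^{-1}$. So further moves achieve $t_j=v'_j$.

The $v'_j$ commute with $L$. By Proposition \ref{PropSlide}, the set $\bigcup g_iS_ig_i^{-1}\cup R'$ is an Artin generating set whose graph is a slide of the graph of $S$. It contains $R'$, and its other vertices and its large edges are conjugate to those of $S\setminus R$. We conclude by induction.
\end{pf}

\begin{thm} \textbf{(Theorem A)}
Let $\Gamma$ be locally reducible. Then $A_\Gamma\cong A_{\Gamma'}$ if and only if $\Gamma$ and $\Gamma'$ are related by twists and slides, and this is decidable.
\end{thm}

\begin{pf}
Twists and slides preserve the Artin group, by \cite{BMMN} and Proposition \ref{PropSlide}. Conversely, suppose that $A_\Gamma\cong A_{\Gamma'}$. By Theorem \ref{ThmE}, $\Gamma'$ is locally reducible. By Theorem \ref{ThmD}, we can identify the groups so that $S$ and $S'$ agree outside their sets of right-angled vertices. Proposition \ref{PropMain} applies.

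Twists and slides preserve the number of vertices and the set of labels, so only finitely many graphs are related to $\Gamma$. A conjugation between subsets of $S$ is a composite of elementary ones, given by longest elements of spherical subsets \cite{Deo}. So the groups $Q_i$ can be computed. There are finitely many states, and hence all the graphs related to $\Gamma$ can be listed.
\end{pf}

\begin{coro} \textbf{(Theorem B)}
If $\Gamma$ is $2$-dimensional, or even, or locally reducible without right-angled vertices, then $A_\Gamma\cong A_{\Gamma'}$ if and only if $\Gamma$ and $\Gamma'$ are twist-equivalent. In the even case this means that $\Gamma\cong\Gamma'$.
\end{coro}

\begin{pf}
The three classes are closed under twists, so it is enough to see that slides have no effect. Without right-angled vertices there are no slides. In the even case distinct generators are not conjugate in $W$. So the $Q_i$ are trivial, and twists do not change the graph either.

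In the $2$-dimensional case, $L=v^\perp$ spans no edge. If $|L|\geq2$, then $W_L$ is infinite and irreducible, so its normaliser is $W_L\times W_{L^\perp}$ \cite{Deo}. Distinct elements of $L$ are not conjugate in $W_L$. So the $Q_i$ are trivial again.
\end{pf}

\subsection{Twists do not suffice.}

Consider Definition \ref{DefSlide} with $k=2$ and $r=1$. Suppose that a permutation $q$ satisfies
\begin{equation}\label{EqQ}
q\in\langle Q_1,Q_2\rangle\qquad\text{and}\qquad q\in\langle Q_1,qQ_2q^{-1}\rangle.
\end{equation}
Then $(1,1;1)\to(1,1;q)\to(1,q;q)\to(1,q;1)$ is a sequence of moves. So reattaching $S_2$ by $q$ is a slide.

\begin{thm} \textbf{(Theorem C)}
For the graphs described in Theorem C, we have $A_\Gamma\cong A_{\Gamma'}$ and $W_\Gamma\not\cong W_{\Gamma'}$.
\end{thm}

\begin{pf}
Put $S_1=L\cup\{x,y,p\}$, $S_2=L\cup\{u,w\}$ and $R=\{v\}$. The sets $\{l_1,x,l_2\}$, $\{l_3,y,l_4\}$ and $\{l_2,u,l_3\}$ have type $A_3$, and each is orthogonal to the other two elements of $L$. Their longest elements show that $Q_1$ contains $(l_1\,l_2)$ and $(l_3\,l_4)$, and that $Q_2$ contains $(l_2\,l_3)$.

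These transpositions generate the symmetric group $\mathfrak S_4$, and $q=(l_1\,l_4)$ commutes with $(l_2\,l_3)$. So \eqref{EqQ} holds. The corresponding slide produces $\Gamma'$, whence $A_\Gamma\cong A_{\Gamma'}$.

We turn to the Coxeter groups. The group $W_\Gamma$ is the amalgam over $D=W_L\cong(\Z/2)^4$ of the three finite groups
$$W_1=W_{S_1}\cong W(D_4)\times\mathfrak S_4,\quad W_2=W_{S_2}\cong\mathfrak S_4\times\mathfrak S_3\times\Z/2,\quad W_3=D\times\langle v\rangle.$$
We use primes for $\Gamma'$. Then $W'_1=W_1$, while $Z(W_2)=\langle l_4\rangle$ and $Z(W'_2)=\langle l_1\rangle$.

Let $N$ be the normaliser of $D$ in $W_\Gamma$, and put $H_i=(N\cap W_i)/D$. The groups $H_1$ and $H_2$ are non-trivial. Every edge of the Bass--Serre tree fixed by $D$ has stabiliser $D$. So $N$ acts on the fixed subtree with the same quotient graph, and
$$N/D=H_1*H_2*\langle v\rangle.$$

Suppose that $f:W_\Gamma\to W_{\Gamma'}$ is an isomorphism. The maximal finite subgroups are the conjugates of the $W_i$, which have distinct orders. So $f(W_i)=g_iW'_ig_i^{-1}$ for some $g_i$. The group $f(D)$ has order $16$ and fixes two distinct vertices, so it is an edge stabiliser. After a conjugation we have $f(D)=D$. The vertex fixed by $f(W_i)$ then lies in the fixed subtree of $D$, so we can take $g_i\in N'$.

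Let $\rho$ be the retraction of $W_{\Gamma'}$ that kills $v$. It is the identity on $D$, so $g_i$ and $\rho(g_i)$ act on $D$ in the same way. The three groups $g_iH'_ig_i^{-1}$ generate $N'/D$, and $\rho$ kills the third. So the two groups $\rho(g_i)H'_i\rho(g_i)^{-1}$, for $i=1,2$, generate $H'_1*H'_2$.

By ping-pong, two vertex stabilisers in the tree of a free product can only generate the whole group if the vertices are adjacent. Therefore $\rho(g_i)=hh_i$ for $i=1,2$, with $h\in N'$ and $h_i\in N'\cap W'_i$. Define isomorphisms
$$f_i:W_i\to W'_i,\qquad f_i(\gamma)=h_ig_i^{-1}f(\gamma)\,g_ih_i^{-1}.$$
On $D$, both are equal to $\gamma\mapsto h^{-1}f(\gamma)h$.

Considering centres, we get $f_2(l_4)=l_1$. So $f_1$ is an automorphism of $W(D_4)\times\mathfrak S_4$ that sends $l_4$ to $l_1$. But the conjugacy class of $l_4$ has $6$ elements, and that of $l_1$ has $12$. This is a contradiction.
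\end{pf}

The graphs of Theorem C are not locally reducible. Our last example shows that slides are also needed in Theorem A.

\begin{ex}\label{ExLocRed}
Let $S_1=\{a_1,\dots,a_9\}$ and $S_2=\{b_1,\dots,b_7,c\}$ span complete graphs. Give the sixteen edges of the cycles $a_1\cdots a_9$ and $b_1\cdots b_7$ distinct odd labels at least $5$, and label the other edges $2$. Identify
$$l_1=a_1=b_1,\qquad l_2=a_3=b_3,\qquad l_3=a_5=b_5,\qquad l_4=a_7=c,$$
and add a right-angled vertex $v$ with $v^\perp=L=\{l_1,\dots,l_4\}$. The resulting graph $\Gamma$ is locally reducible.

Conjugation by the longest element of an odd edge moves a vertex across that edge, and it fixes the vertices orthogonal to the edge. Advancing the elements of $L$ one at a time around each cycle, we find $(l_1\,l_2\,l_3\,l_4)\in Q_1$ and $(l_1\,l_2\,l_3)\in Q_2$. These generate $\mathfrak S_4$, and $q=(l_1\,l_2)$ inverts the second. So \eqref{EqQ} holds. Let $\Gamma'$ be the resulting slide.

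The labels orient the two cycles. Each cycle therefore gives a cyclic order to their three common vertices. These two orders agree in $\Gamma$ and disagree in $\Gamma'$.

Twists cannot change this. A twist carries maximal complete subgraphs to isomorphic ones, so we can follow $S_1$ and $S_2$ through a sequence of twists. A twist over $J$ can only alter the way they are glued if $J$ is an odd edge and $S_1\cap S_2\subseteq J\cup J^\perp$. Then $J\cup(S_1\cap S_2)$ spans a complete graph containing a large edge, so it lies in $S_1$ or in $S_2$. The effect is to move at most one common vertex to an adjacent unoccupied position on one of the cycles. The intersection still consists of four commuting vertices, and the cyclic orders are preserved.

Hence $A_\Gamma\cong A_{\Gamma'}$, although $\Gamma$ and $\Gamma'$ are not twist-equivalent.
\end{ex}

\end{document}
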